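\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{fact}[thm]{Fact}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Cayl}{\mathrm{Cayl}}
\newcommand{\gr}{\mathrm{gr}}

\title{Focal hyperbolic structures and exponential distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We characterise the finitely generated groups that admit a focal action on a hyperbolic space, together with the possible Busemann quasimorphisms. In particular, a finitely generated amenable group acts non-elementarily on a hyperbolic space if and only if its commutator subgroup is infinitely generated or exponentially distorted. The proofs rely on a star-shaped set, the amoeba of the group, which detects focal actions near the origin, the Bieri--Neumann--Strebel invariant at infinity, and growth rates of automorphisms in between. Every closed star-shaped subset of $\R^n$ is the amoeba of a finitely generated solvable group. As an application, we prove that an arbitrary group has no focal hyperbolic structure if and only if its unbounded hyperbolic structures are pairwise non-comparable.
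\end{abstract}

\tableofcontents

\section{Introduction}

\noindent
Abbott, Balasubramanya, and Osin \cite{ABO} organised the cobounded actions of a group $G$ on hyperbolic spaces into a poset $\mathcal{H}(G)$. Given two generating sets $X,Y \subset G$, possibly infinite, one says that $Y$ \emph{dominates} $X$ if $Y$ is bounded for the word metric of $X$. A \emph{hyperbolic structure} is a class $[X]$ of generating sets, up to mutual domination, whose Cayley graphs are hyperbolic. A structure is bounded, lineal, focal, or of general type, and the last two kinds are called \emph{non-elementary}. A focal structure has a global fixed point at infinity, hence a Busemann quasimorphism $G \to \R$. For a group without non-abelian free subgroups, every non-elementary structure is focal.

\medskip \noindent
So far, focal structures have been determined one family of groups at a time, mostly by means of the confining subsets of Caprace, Cornulier, Monod, and Tessera \cite{CCMT}. This has been done for lamplighter groups \cite{Bal}, for several families of metabelian groups \cite{ARlargest,AR,ABR23,ABR24}, and by Genevois and Tournier for the Houghton groups $H_n$, which have exactly $n$ focal structures \cite{GT}. See also \cite{BFFZ} for Thompson's group $F$ and \cite{Cap} for horocyclic products. For general finitely generated groups, Brown's theorem \cite{Brown} settles the case of real trees: the characters coming from focal actions on them form, up to sign, the complement of the Bieri--Neumann--Strebel (BNS) invariant $\Sigma^1(G)$. By \cite{BNS}, such an action exists precisely when $[G,G]$ is not finitely generated. This criterion misses many focal actions, for instance those of polycyclic groups on the hyperbolic plane.

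\medskip \noindent
Genevois and Tournier single out as the central problem of the subject that of finding which posets occur and what they reveal about the group \cite{GT}. In this article, we identify what the presence of a focal structure reveals about an arbitrary finitely generated group. Our main result is the counterpart for hyperbolic spaces of the theorems of Bieri--Neumann--Strebel and Brown.

\begin{thm}\label{thm:Main}
Let $G$ be a finitely generated group and $N \lhd G$ a normal subgroup with $G/N$ abelian. The following assertions are equivalent:
\begin{itemize}
	\item[(i)] $G$ has a focal hyperbolic structure whose Busemann quasimorphism vanishes on $N$;
	\item[(ii)] $G$ has a focal action on a hyperbolic space, cobounded or not, whose Busemann quasimorphism vanishes on $N$;
	\item[(iii)] in some hyperbolic structure of $G$, the subgroup $N$ is unbounded but contains no loxodromic element;
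	\item[(iv)] $N$ is not finitely generated, or it is exponentially distorted in $G$.
\end{itemize}
If they fail, then $N$ is finitely generated and its distortion in $G$ is at most $e^{o(n)}$.
\end{thm}

\noindent
The amenable groups that admit an action with a loxodromic element are described in \cite{NL}. Taking $N=[G,G]$, we obtain the corresponding description for non-elementary actions.

\begin{cor}\label{cor:Amenable}
A finitely generated amenable group acts non-elementarily on some hyperbolic space if and only if its commutator subgroup is not finitely generated or is exponentially distorted.
\end{cor}

\noindent
For a non-amenable group, a Busemann quasimorphism need not be a morphism \cite[Example~3.12]{CCMT}. The next theorem covers this case too. Call a non-zero homogeneous quasimorphism $\beta : G \to \R$ \emph{focal} if a positive multiple of $\beta$ is the Busemann quasimorphism of a focal hyperbolic structure. Fix a finite generating set of $G$. For $r \geq 0$, let $\Delta_\beta^r(n) \in \mathbb{N} \cup \{\infty\}$ be the least $m$ such that any two vertices of the half-space $\{\beta \leq 0\}$ at distance $\leq n$ are connected by a path with $\leq m$ edges inside $\{\beta \leq r\}$.

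\begin{thm}\label{thm:HalfSpace}
Let $G$ be a finitely generated group and $\beta$ a non-zero homogeneous quasimorphism.
\begin{itemize}
	\item If $\beta$ is focal, there is $c>0$ such that, for every $r \geq 0$, we have $\Delta_\beta^r(n) \geq e^{cn}$ for all large $n$.
	\item If $\beta$ is not focal, there is $r \geq 0$ such that $\Delta_\beta^r$ is finite and $\Delta_\beta^r(n) \leq e^{o(n)}$.
\end{itemize}
\end{thm}

\noindent
In the first case, we also construct an explicit increasing sequence of focal structures that is cofinal among those associated with $\beta$ (Corollary~\ref{cor:Cofinal}). We do not describe all the structures below this sequence, which can be very complicated \cite{BFFZ}.

\medskip \noindent
Both theorems come from one construction. Give each edge $\{x,y\}$ of the Cayley graph the length $\max(e^{\beta(x)},e^{\beta(y)})$. We define the \emph{amoeba} $\A(G)$ to consist of $0$ and of the homogeneous quasimorphisms $\beta$ for which $\{\beta \leq 0\}$ has infinite diameter in the resulting metric. This set is usually not a cone, and different scales carry different information. Below, $\gr_N(g)$ is the exponential growth rate of the automorphism $x \mapsto gxg^{-1}$ of $N$, and a non-empty set $B$ is \emph{star-shaped} if $[0,1] \cdot B \subset B$.

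\begin{thm}\label{thm:Amoeba}
For every finitely generated group $G$, the set $\A(G) \cap \Hom(G,\R)$ is closed and star-shaped. Moreover:
\begin{itemize}
	\item[(i)] a character $\chi \neq 0$ is focal if and only if $r \chi \in \A(G)$ for some $r>0$;
	\item[(ii)] $[-\chi] \notin \Sigma^1(G)$ if and only if $r\chi \in \A(G)$ for every $r>0$;
	\item[(iii)] if $N \lhd G$ is finitely generated and $G/N$ is abelian, then, for every $g \in G$,
	$$\gr_N(g) = \max \{ \chi(g) \mid \chi \in \A(G), \ \chi(N)=0 \}.$$
\end{itemize}
Conversely, every closed star-shaped subset of $\R^n$ is the amoeba of a finitely generated solvable group.
\end{thm}

\noindent
It follows that the subsets of a sphere that occur as sets of focal characters are exactly the countable unions of closed sets (Corollary~\ref{cor:Fsigma}). We also give two applications whose statements do not involve hyperbolic spaces. The mapping torus of an exponentially growing automorphism of any finitely generated group has uniform exponential growth (Corollary~\ref{cor:UEG}); and, in genus at least four, the Johnson kernel is subexponentially distorted in the Torelli group (Corollary~\ref{cor:Torelli}).

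\begin{remark}
It is observed in \cite[Remark~1.2]{GT} that the focal structures of $H_n$ match its BNS invariant. By Theorem~\ref{thm:Amoeba}, the focal characters of a group are those predicted by $\Sigma^1$ exactly when $\A(G) \cap \Hom(G,\R)$ is a cone; thus $\A(H_n)$ is a union of $n$ rays. In contrast, the amoeba of Baumslag's metabelian group is the amoeba of a complex line in the sense of \cite{GKZ}, which explains our terminology (Remark~\ref{rem:Baumslag}). Item (ii) is a non-commutative analogue of the relation between amoebas, logarithmic limit sets, and valuations \cite{Ber,BG}; see \cite{Suc} for tropical bounds on $\Sigma^1$. For $3$-manifold groups and free-by-cyclic groups, the dependence of growth rates on the character is studied in \cite{Fried,DKL}.
\end{remark}

\noindent
Let us indicate where the ingredients come from. Rescaling a Cayley graph goes back to Floyd \cite{Floyd}; see also \cite{BHK}. We convert the rescaled metric into a hyperbolic one by the cone formula of Bonk and Schramm \cite{BS}, and we go back by Frink's chain lemma \cite{Frink}. Our criterion for lying outside the amoeba (Proposition~\ref{prop:Criterion}) is modelled on the $\Sigma^1$-criterion \cite{BNS,Strebel}. The coarse connectedness of half-spaces of quasimorphisms is studied by Manning \cite{Man05} and by Heuer and Kielak \cite{HK}. The step that turns the absence of focal actions into a bound on distortion is a maximum principle for geodesics of rescaled metrics (Proposition~\ref{prop:Max}).

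\paragraph{The order on $\mathcal{H}(G)$.} The construction also applies to infinite generating sets. It then shows that any relation between two distinct unbounded structures forces focal structures to exist.

\begin{thm}\label{thm:Order}
Let $G$ be an arbitrary group.
\begin{itemize}
	\item[(i)] If a structure of general type dominates an oriented lineal structure, then two non-comparable focal structures lie between them.
	\item[(ii)] If a structure of general type strictly dominates an unbounded structure, then it dominates at least $2^{\aleph_0}$ pairwise non-comparable focal structures.
	\item[(iii)] $G$ has no focal structure if and only if its unbounded hyperbolic structures are pairwise non-comparable.
\end{itemize}
\end{thm}

\noindent
In particular, every acylindrically hyperbolic group has at least $2^{\aleph_0}$ focal structures, even if it has Property (T). Item (ii) uses the quasimorphisms of Bestvina and Fujiwara \cite{BF}. It complements the dichotomy of Osin and Oyakawa \cite{OO}, according to which the general type structures of a countable group either form an antichain or contain chains and antichains of cardinality $2^{\aleph_0}$.

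\section{Preliminaries}\label{section:Prelim}

\noindent
This section fixes our conventions and records three elementary lemmas.

\paragraph{Actions on hyperbolic spaces.} Generating sets are symmetric. The edges of $\Cayl(G,S)$ are the pairs $\{g,gs\}$, and we write $\|\cdot\|_S$ and $d_S$ for the word length and the word metric. A hyperbolic space is a geodesic space whose Gromov products satisfy $(x|z)_w \geq \min((x|y)_w,(y|z)_w) - \delta$ for some constant $\delta \geq 0$.

\medskip \noindent
An isometric action on a hyperbolic space is \emph{bounded}, \emph{horocyclic}, or \emph{lineal} if its limit set has respectively zero, one, or two points. Otherwise, it is \emph{focal} if it fixes a point at infinity, which is then unique, and \emph{of general type} if it does not. The horocyclic actions are the unbounded actions without loxodromic elements, and they are never cobounded. A group with an action of general type contains a non-abelian free subgroup. A lineal action is \emph{oriented} if it fixes its two limit points. See \cite[Section~3]{CCMT} and \cite[Section~4]{ABO}.

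\paragraph{Quasimorphisms.} Let $Q(G)$ be the space of homogeneous quasimorphisms $G \to \R$, and let
$$D(\beta):= \sup_{g,h \in G} |\beta(gh)-\beta(g)-\beta(h)|$$
be the defect of $\beta \in Q(G)$. Elements of $Q(G)$ are invariant under conjugation, and they vanish if they are bounded. When $G$ is amenable, they are all \emph{characters}, i.e.\ morphisms to $\R$ \cite{scl}. Given a generating set $S$, let $Q_S(G) \subset Q(G)$ be the subspace of those $\beta$ that are bounded on $S$. Such a $\beta$ is $L$-Lipschitz on $(G,d_S)$, where $L:= \sup_S |\beta| + D(\beta)$.

\begin{lemma}\label{lem:QM}
Let $\beta, \gamma \in Q(G)$ with $\beta \neq 0$.
\begin{itemize}
	\item[(i)] If $\gamma$ is bounded on $\{|\beta| \leq C\}$ for every $C$, then $\gamma \in \R \beta$.
	\item[(ii)] If $\beta$ vanishes on $[G,G]$, then $\beta$ is a character.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $t$ with $\beta(t)>0$. Every element of $G$ has the form $t^k x$ with $|\beta(x)| \leq \beta(t)+D(\beta)$. Under the assumption of (i), the quasimorphism $\beta(t)\gamma - \gamma(t)\beta$ is therefore bounded, hence zero. For (ii), note that $(gh)^n \in g^nh^n[G,G]$, so that $n |\beta(gh)-\beta(g)-\beta(h)| \leq 2D(\beta)$ for every $n \geq 1$.
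\end{proof}

\paragraph{Busemann quasimorphisms.} Let $G$ act on a hyperbolic space $Z$ and fix a point $\xi \in \partial Z$. Choose $o \in Z$ and a sequence $z_n \to \xi$. There are a unique $\beta \in Q(G)$ and a constant $E$ such that, for every $g \in G$,
\begin{equation}\label{eq:Busemann}
|d_Z(o,z_n)-d_Z(go,z_n) - \beta(g)| \leq E \quad \text{for all large } n.
\end{equation}
We call $\beta$ the \emph{Busemann quasimorphism}; so it is homogeneous by convention. An element $g$ is loxodromic if and only if $\beta(g) \neq 0$, and then $\xi$ is its attracting point if and only if $\beta(g)>0$. See \cite[Section~4.1]{Man08} or \cite[Section~3]{CCMT}. By \eqref{eq:Busemann}, we have $|\beta(g)| \leq d_Z(o,go)+E$.

\begin{lemma}\label{lem:Lineal}
Assume that $\beta \neq 0$. If the set $\{|\beta| \leq C\} \cdot o$ is bounded for every $C$, then the action is lineal. Otherwise, it is focal.
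\end{lemma}

\begin{proof}
The action fixes $\xi$ and has a loxodromic element $t$, so it is lineal or focal. If the sets in question are bounded, then, as in the proof of Lemma~\ref{lem:QM}, the orbit $Go$ lies in a neighbourhood of $\langle t \rangle o$, and the action is lineal. Conversely, in a lineal action, the quasigeodesics $g \langle t \rangle o$ all have the same endpoints and the same constants. By the Morse lemma, each point $go$ is uniformly close to some $t^k o$. Then $\beta(g)-k\beta(t)$ is uniformly bounded, so a bound on $|\beta(g)|$ gives a bound on $|k|$ and on $d_Z(o,go)$.
\end{proof}

\noindent
Every non-zero $\beta \in Q(G)$ defines an oriented lineal structure $\mathcal{L}_\beta:=[\{|\beta| \leq C\}]$, with $C$ large, for which $\beta$ is a quasi-isometry to $\R$ \cite[Lemma~4.15]{ABO}. Thus $[X]$ dominates $\mathcal{L}_\beta$ if and only if $\beta \in Q_X(G)$. By Lemma~\ref{lem:Lineal}, all oriented lineal structures have this form.

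\paragraph{Chains.} We will use the following version of a lemma of Frink \cite{Frink}.

\begin{lemma}\label{lem:Frink}
Let $q : G \times G \to [0,\infty)$ satisfy $q(x,z) \leq \sqrt{2} \max(q(x,y),q(y,z))$ for all $x,y,z$. Then $q(x_0,x_n) \leq 2 \sum_{i=1}^n q(x_{i-1},x_i)$ for all $n \geq 1$ and $x_0, \ldots, x_n \in G$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the sum, and choose $j$ so that the terms with $i<j$ and the terms with $i>j$ each add up to at most $\sigma/2$. By induction on $n$, we have $q(x_0,x_{j-1}) \leq \sigma$ if $j>1$ and $q(x_j,x_n) \leq \sigma$ if $j<n$. As $q(x_{j-1},x_j) \leq \sigma$, at most two applications of the assumption give $q(x_0,x_n) \leq 2\sigma$.
\end{proof}

\section{The amoeba of a group}\label{section:Amoeba}

\noindent
Let $G$ be a group with a generating set $S$, possibly infinite. Given a function $f : G \to \R$, the \emph{$f$-length} of an edge $\{x,y\}$ of $\Cayl(G,S)$ is $\max(e^{f(x)},e^{f(y)})$. The $f$-length of a path is the sum of the $f$-lengths of its edges, and $\rho_f(x,y)$ is the infimum of the $f$-lengths of the paths from $x$ to $y$. This is a metric on $G$.

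\begin{definition}
The \emph{amoeba} $\A_S(G)$ consists of $0$ and of the $\beta \in Q_S(G)$ such that $\{\beta \leq 0\}$ has infinite $\rho_\beta$-diameter.
\end{definition}

\noindent
Since $\beta$ is Lipschitz, replacing $S$ with an equivalent generating set changes $\rho_\beta$ by a bounded factor. Hence $\A_S(G)$ only depends on $[S]$. We denote it by $\A(G)$ when $S$ is finite. Section~\ref{section:Criterion} provides a test for membership in the amoeba, and Section~\ref{section:Characters} interprets this test for characters.

\subsection{A contraction criterion}\label{section:Criterion}

\noindent
Fix a non-zero $\beta \in Q_S(G)$, with defect $D$ and Lipschitz constant $L$ as in Section~\ref{section:Prelim}, and write $\rho:=\rho_\beta$. Left multiplication acts by approximate similarities:
\begin{equation}\label{eq:Similarity}
e^{\beta(g)-D} \rho(x,y) \leq \rho(gx,gy) \leq e^{\beta(g)+D} \rho(x,y) \quad \text{for all } g,x,y \in G.
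\end{equation}
Fix $t \in G$ with $\beta(t)>0$. By \eqref{eq:Similarity}, $\rho(xt^{-k},xt^{-k-1}) \leq e^{\beta(x)-k\beta(t)+2D}\rho(1,t^{-1})$. Summing a geometric series, we find a constant $C_t$ such that
\begin{equation}\label{eq:Ray}
\rho(x,xt^{-n}) \leq \sum_{k \geq 0} \rho(xt^{-k},xt^{-k-1}) \leq C_t e^{\beta(x)} \quad \text{for all } x \in G, \ n \geq 0.
\end{equation}

\begin{prop}\label{prop:Criterion}
For every non-zero $\beta \in Q_S(G)$, the following assertions are equivalent:
\begin{itemize}
	\item[(i)] $\beta \notin \A_S(G)$;
	\item[(ii)] there is $C$ such that $\rho(x,y) \leq C \max(e^{\beta(x)},e^{\beta(y)})$ for all $x,y \in G$;
	\item[(iii)] there is $u \in G$ such that $\sup_{s \in S} \rho(u,su)< e^{-D}$.
\end{itemize}
\end{prop}

\begin{proof}
Assume (i) and let $R$ be the diameter of $\{\beta \leq 0\}$. Given $x,y \in G$, set $M:= \max(\beta(x),\beta(y))$ and choose $k \in \Z$ with $M+D \leq k\beta(t) < M+D+\beta(t)$. Both $t^{-k}x$ and $t^{-k}y$ lie in $\{\beta \leq 0\}$, so \eqref{eq:Similarity} gives
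$$\rho(x,y) \leq e^{k\beta(t)+D}R \leq Re^{2D+\beta(t)} e^M.$$
This is (ii). If (ii) holds, then $\rho(t^{-n},st^{-n}) \leq Ce^{L-n\beta(t)}$ for every $s \in S$, and (iii) follows with $u=t^{-n}$ for $n$ large.

\medskip \noindent
Assume (iii) and set $\theta:= e^D \sup_{s \in S} \rho(u,su)<1$. For every edge $\{g,gs\}$, we have $\rho(gu,gsu) \leq \theta e^{\beta(g)}$, which is at most $\theta$ times the $\beta$-length of the edge. Therefore $\rho(xu,yu) \leq \theta \rho(x,y)$ for all $x,y \in G$. The triangle inequality now yields
$$(1-\theta) \rho(x,y) \leq \rho(x,xu)+\rho(y,yu) \leq e^D \rho(1,u) \left( e^{\beta(x)}+e^{\beta(y)} \right),$$
which implies (i).
\end{proof}

\begin{cor}\label{cor:Closed}
The set $\A_S(G)$ is star-shaped. If $S$ is finite, its intersection with every finite-dimensional subspace of $Q(G)$ is closed.
\end{cor}

\begin{proof}
For $r \geq 1$, the inequality $\sum a_i^r \leq (\sum a_i)^r$ for non-negative numbers gives
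\begin{equation}\label{eq:Snowflake}
\rho_{r\beta} \leq \rho_\beta^{\,r}.
\end{equation}
So $\beta \notin \A_S(G)$ implies $r\beta \notin \A_S(G)$. If $S$ is finite, Proposition~\ref{prop:Criterion}(iii) is witnessed by finitely many paths. Their $\beta$-lengths and the seminorm $D(\beta)$ are continuous on every finite-dimensional subspace, so the condition is open there.
\end{proof}

\subsection{Characters}\label{section:Characters}

\noindent
In this subsection, $S$ is finite and $\chi$ is a non-zero character. A \emph{$\chi$-action} is an action of $G$ on a non-empty complete metric space such that $d(gp,gq)=e^{\chi(g)}d(p,q)$ for all $g,p,q$. In a $\chi$-action, each element $g$ with $\chi(g) \neq 0$ has a unique fixed point $p_g$, by Banach's theorem. In particular, the centraliser of $g$ fixes $p_g$. The basic example is the action of $G$ on the completion $\widehat{G}_\chi$ of $(G,\rho_\chi)$. In this example, \eqref{eq:Ray} shows that $p_t = \lim_{n \to + \infty} t^{-n}$ whenever $\chi(t)>0$.

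\begin{prop}\label{prop:Similarity}
If $\chi \in \A(G)$, then $G$ has no global fixed point in $\widehat{G}_\chi$. If $\chi \notin \A(G)$, then every $\chi$-action has a global fixed point.
\end{prop}

\begin{proof}
Fix $t$ with $\chi(t)>0$. If $G$ fixes a point of $\widehat{G}_\chi$, this point is $p_t$. Then $\rho_\chi(t^{-n},st^{-n}) \to 0$ for each of the finitely many $s \in S$, and $\chi \notin \A(G)$ by Proposition~\ref{prop:Criterion}.

\medskip \noindent
Now assume that $\chi \notin \A(G)$, consider any $\chi$-action, and set $p:=p_t$. Since $d(gp,gsp)=e^{\chi(g)}d(p,sp)$, the map $g \mapsto gp$ is $M$-Lipschitz on $(G,\rho_\chi)$, where $M:= \max_{s \in S} d(p,sp)$. For every $g \in G$, Proposition~\ref{prop:Criterion}(ii) gives
$$d(p,gp)=d(t^{-n}p,gt^{-n}p) \leq M \rho_\chi(t^{-n},gt^{-n}) \underset{n \to + \infty}{\longrightarrow} 0.$$
So $G$ fixes $p$.
\end{proof}

\noindent
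We use the convention that $[\chi] \in \Sigma^1(G)$ when $\{\chi \geq 0\}$ spans a connected subgraph of $\Cayl(G,S)$; see \cite{Strebel}.

\begin{prop}\label{prop:BNS}
We have $[-\chi] \in \Sigma^1(G)$ if and only if $r\chi \notin \A(G)$ for some $r>0$.
\end{prop}

\begin{proof}
Assume that $\{\chi \leq 0\}$ is connected, and fix $v$ with $\chi(v)<0$. The translate $\{\chi \leq \chi(v)\}$ is connected as well. Choose $u$ so that $u$ and all the $su$, $s \in S$, lie in this translate, and connect $u$ to each $su$ inside it. The $r\chi$-lengths of these finitely many paths tend to $0$ as $r \to +\infty$. So $r\chi \notin \A(G)$ for large $r$, by Proposition~\ref{prop:Criterion}.

\medskip \noindent
Conversely, assume that $r\chi \notin \A(G)$. Let $x,y \in \{\chi \leq 0\}$ and choose $s \in S$ with $\chi(s)<0$. Inside the half-space, $x$ is connected to $xs^n$ and $y$ to $ys^n$ for every $n \geq 0$. For large $n$, Proposition~\ref{prop:Criterion}(ii) provides a path from $xs^n$ to $ys^n$ of $r\chi$-length less than $1$. Such a path stays in the half-space.
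\end{proof}

\section{Construction of focal structures}\label{section:Focal}

\noindent
We now prove that the amoeba records the focal actions. Again, $S$ is allowed to be infinite.

\begin{thm}\label{thm:Focal}
Let $G$ be a group, $S$ a generating set, and $\beta \in Q_S(G)$ non-zero.
\begin{itemize}
	\item[(i)] If $\beta \in \A_S(G)$, then there is a focal hyperbolic structure $\F_\beta$, dominated by $[S]$, whose Busemann quasimorphism is a positive multiple of $\beta$.
	\item[(ii)] Assume that $\beta$ is the Busemann quasimorphism of a focal action on a hyperbolic space $Z$, and that $S \cdot o$ is bounded for some $o \in Z$. For every sufficiently small $\epsilon>0$, we have $\epsilon\beta \in \A_S(G)$, and the orbit map $G \to Z$ is Lipschitz for the word metrics of $\F_{\epsilon\beta}$.
\end{itemize}
\end{thm}

\subsection{From the amoeba to focal structures}

\noindent
We keep the notation $\rho,D,L,t,C_t$ of Section~\ref{section:Criterion}. Following the cone construction of \cite[Section~7]{BS}, set
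$$h(x,y):= \rho(x,y)+ \max(e^{\beta(x)},e^{\beta(y)}) \quad \text{and} \quad d_\beta(x,y):= 2 \log h(x,y) - \beta(x)-\beta(y).$$
From the definition and from \eqref{eq:Similarity}, we get
\begin{equation}\label{eq:AlmostInvariant}
d_\beta(x,y) \geq |\beta(x)-\beta(y)| \quad \text{and} \quad |d_\beta(gx,gy)-d_\beta(x,y)| \leq 4D.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:Focal}(i).]
We show that $d_\beta$ is quasi-isometric to a hyperbolic word metric, and then we identify the type of the action.

\begin{claim}\label{claim:FourPoint}
The function $d_\beta$ is a metric satisfying Gromov's four-point condition.
\end{claim}

\noindent
It is symmetric, non-negative, and zero exactly on the diagonal. Expanding the product, we find
$$h(x,y)h(y,z) \geq e^{\beta(y)} \left( \rho(x,y)+\rho(y,z)+ \max(e^{\beta(x)},e^{\beta(z)}) \right) \geq e^{\beta(y)}h(x,z),$$
which is the triangle inequality for $d_\beta$. Note that $h$ also satisfies the triangle inequality. We claim that
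$$h(x,y)h(z,w) \leq 4 \max \left( h(x,z)h(y,w), \ h(x,w)h(y,z) \right).$$
By symmetry, we can assume that $h(x,z)$ is the smallest of the four factors on the right. Then $h(x,y) \leq 2h(y,z)$ and $h(z,w) \leq 2h(x,w)$, as required. Taking logarithms,
$$d_\beta(x,y)+d_\beta(z,w) \leq \max \left( d_\beta(x,z)+d_\beta(y,w), \ d_\beta(x,w)+d_\beta(y,z) \right) + 2 \log 4.$$
Claim~\ref{claim:FourPoint} is proved.

\begin{claim}\label{claim:QI}
For $R$ large enough, $X:= \{g \in G \mid d_\beta(1,g) \leq R \text{ or } d_\beta(1,g^{-1}) \leq R\}$ contains $S$, and the identity $(G,d_X) \to (G,d_\beta)$ is a quasi-isometry.
\end{claim}

\noindent
We have $d_\beta(1,s) \leq 2\log 2+3L$ for every $s \in S$, so $X$ contains $S \cup \{t\}$ for $R$ large. By \eqref{eq:AlmostInvariant}, $d_\beta \leq (R+4D)d_X$. For the other inequality, fix $x,y \in G$ and write $h:=h(x,y)$. As $\log h \geq \max(\beta(x),\beta(y))$, there are integers $i,j \geq 0$ such that $\beta(x)+i\beta(t)$ and $\beta(y)+j\beta(t)$ belong to $[\log h, \log h + \beta(t))$. In particular,
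$$(i+j)\beta(t) \leq d_\beta(x,y)+2\beta(t).$$
Set $x':=xt^i$, $y':=yt^j$, and $a:=\beta(t)+D$. Both $\beta(x')$ and $\beta(y')$ are within $a$ of $\log h$. By \eqref{eq:Ray}, both $\rho(x',x)$ and $\rho(y',y)$ are at most $C_te^a h$. Hence $h(x',y') \leq (1+e^a+2C_te^a)h$, and
$$d_\beta(x',y') \leq R_0:= 2 \log(1+e^a+2C_te^a)+2a.$$
If $R \geq R_0+4D$, then $x'^{-1}y' \in X$, and so $d_X(x,y) \leq i+j+1 \leq d_\beta(x,y)/\beta(t)+3$. Claim~\ref{claim:QI} is proved.

\medskip \noindent
A metric space satisfying the four-point condition embeds isometrically into a geodesic hyperbolic space \cite[Theorem~4.1]{BS}. A geodesic space that embeds quasi-isometrically into a geodesic hyperbolic space is hyperbolic \cite[Theorem~III.H.1.9]{BH}. Therefore $\Cayl(G,X)$ is hyperbolic. We define $\F_\beta:=[X]$. It does not depend on the large constant $R$, and it is dominated by $[S]$. By \eqref{eq:AlmostInvariant}, $\beta$ is bounded on $X$, so $t$ is loxodromic.

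\begin{claim}\label{claim:Fixed}
For every $g \in G$, the sequence $(t^{-n}gt^n)_{n \geq 0}$ is bounded in $(G,d_X)$. Moreover, $Q_X(G)=\R\beta$.
\end{claim}

\noindent
Set $b:=|\beta(g)|+D$, so that $\beta(gt^n)$ is within $b$ of $n\beta(t)$. Going from $t^n$ to $gt^n$ through $1$ and $g$, we deduce from \eqref{eq:Ray} that $h(t^n,gt^n) \leq \rho(1,g)+(2C_t+1)e^{n\beta(t)+b}$. Consequently,
$$\limsup_{n \to + \infty} d_\beta(t^n,gt^n) \leq 2\log(2C_t+1)+3b.$$
By Claim~\ref{claim:QI}, $\limsup_n \|t^{-n}gt^n\|_X$ is bounded by an affine function of $|\beta(g)|$. If $\gamma \in Q_X(G)$, the same is true of $|\gamma(g)|=|\gamma(t^{-n}gt^n)|$, and Lemma~\ref{lem:QM} gives $\gamma \in \R\beta$. Claim~\ref{claim:Fixed} is proved.

\medskip \noindent
It follows that $G$ fixes the attracting point of $t$. The corresponding Busemann quasimorphism lies in $Q_X(G)$ and is positive on $t$, so it is a positive multiple of $\beta$. Suppose that $\F_\beta$ is not focal. By Lemma~\ref{lem:Lineal}, the set $Y:= \{|\beta| \leq \beta(t)+D\}$ is bounded for $d_\beta$, hence for $\rho$. Every element of $\{\beta \leq 0\}$ has the form $yt^{-n}$ with $y \in Y$ and $n \geq 0$. By \eqref{eq:Ray}, this half-space is then bounded for $\rho$, contrary to the assumption $\beta \in \A_S(G)$.
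\end{proof}

\begin{lemma}\label{lem:Compare}
Let $\beta,\gamma \in \A_S(G)$ be non-zero. If $0< \epsilon \leq 1$, then $\F_{\epsilon\beta}$ dominates $\F_\beta$. If $\F_\beta$ dominates $\F_\gamma$, then $\gamma$ is a positive multiple of $\beta$.
\end{lemma}

\begin{proof}
By \eqref{eq:Snowflake} and the subadditivity of $a \mapsto a^\epsilon$, we have $\epsilon d_\beta \leq d_{\epsilon\beta}$. This gives the first assertion. Assume that $\F_\beta=[X]$ dominates $\F_\gamma$. Then $\gamma$ is bounded on $X$, so it is a non-zero multiple of $\beta$ by Claim~\ref{claim:Fixed}. Hence $t$ is loxodromic in $\F_\gamma$. The sequences $(t^{-n}gt^n)_{n \geq 0}$ remain bounded in $\F_\gamma$, so the attracting point of $t$ is the unique global fixed point at infinity of $\F_\gamma$. Thus $\gamma(t)>0$.
\end{proof}

\subsection{From focal actions to the amoeba}

\begin{proof}[Proof of Theorem~\ref{thm:Focal}(ii).]
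Let $\delta$ be a hyperbolicity constant of $Z$, let $(z_n)$ and $E$ be as in \eqref{eq:Busemann}, and set $M:= \sup_{s \in S} d_Z(o,so)$. Define
$$m(x,y):= \tfrac{1}{2} \left( \beta(x)+\beta(y)+d_Z(xo,yo) \right) \quad \text{for } x,y \in G.$$
For fixed $x,y$ and large $n$, the Gromov product $(xo|yo)_{z_n}$ is within $E$ of $d_Z(o,z_n)-m(x,y)$. Therefore
$$m(x,z) \leq \max(m(x,y),m(y,z))+\delta+2E \quad \text{for all } x,y,z \in G.$$
Fix $\epsilon>0$ with $e^{\epsilon(\delta+2E)} \leq \sqrt{2}$, so that Lemma~\ref{lem:Frink} applies to $q:=e^{\epsilon m}$. If $\{x,y\}$ is an edge of $\Cayl(G,S)$, then $q(x,y)$ is at most $e^{\epsilon M/2}$ times its $\epsilon\beta$-length. Hence
\begin{equation}\label{eq:Lower}
e^{\epsilon m(x,y)} \leq 2e^{\epsilon M/2} \rho_{\epsilon\beta}(x,y) \quad \text{for all distinct } x,y \in G.
\end{equation}
By Lemma~\ref{lem:Lineal}, $m(1,\cdot)$ is not bounded above on $\{|\beta| \leq C\}$ for some $C$. Neither is $\rho_{\epsilon\beta}(1,\cdot)$, by \eqref{eq:Lower}. So condition (ii) of Proposition~\ref{prop:Criterion} fails, and $\epsilon\beta \in \A_S(G)$. Finally, taking logarithms in \eqref{eq:Lower} gives
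$$\epsilon \, d_Z(xo,yo) \leq d_{\epsilon\beta}(x,y)+2 \log 2+\epsilon M.$$
Thus the generating set defining $\F_{\epsilon\beta}$ moves $o$ by a bounded amount.
\end{proof}

\noindent
When $S$ is finite, the boundedness assumptions on $S$ are automatic. Theorem~\ref{thm:Focal} and Lemma~\ref{lem:Compare} then give the following statement.

\begin{cor}\label{cor:Cofinal}
Let $G$ be a finitely generated group. A non-zero $\beta \in Q(G)$ is focal if and only if $\epsilon\beta \in \A(G)$ for some $\epsilon>0$. In this case, the structures $\F_{\epsilon\beta/k}$, $k \geq 1$, form a non-decreasing sequence, and every focal structure whose Busemann quasimorphism is a positive multiple of $\beta$ is dominated by one of them. \qed
\end{cor}

\section{Distortion}\label{section:Distortion}

\noindent
In this section, $G$ is a group with a finite generating set $S$. Given a normal subgroup $N$ with $G/N$ abelian, we write
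$$\A(G,N):= \{\chi \in \A(G) \mid \chi(N)=0\}.$$
By Lemma~\ref{lem:QM} and Corollary~\ref{cor:Closed}, this is a closed star-shaped subset of $\Hom(G/N,\R)$. If $N$ has a finite generating set $T$, we set $\log^+:=\max(0,\log)$ and
$$\Delta_N(n):= \max \{ \|x\|_T \mid x \in N, \ \|x\|_S \leq n\}, \qquad \gr_N(g):= \lim_{n \to + \infty} \frac{1}{n} \log^+ \max_{x \in T} \|g^nxg^{-n}\|_T.$$
The limit exists and is finite by submultiplicativity, and it does not depend on $T$. The subgroup $N$ is \emph{exponentially distorted} if $\liminf \frac{1}{n} \log^+ \Delta_N(n)>0$, and \emph{subexponentially distorted} if $\frac{1}{n} \log^+ \Delta_N(n) \to 0$. Theorem~\ref{thm:Main} will follow from an exact formula.

\begin{thm}\label{thm:Formula}
Let $N \lhd G$ with $G/N$ abelian. The subgroup $N$ is finitely generated if and only if $\A(G,N)$ is bounded. In this case,
$$\gr_N(g)= \max_{\chi \in \A(G,N)} \chi(g) \ \text{ for every } g \in G, \quad \text{and} \quad \lim_{n \to + \infty} \frac{\log^+ \Delta_N(n)}{n} = \frac{1}{2} \max_{s \in S} \gr_N(s).$$
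\end{thm}

\noindent
In finite dimension, a closed star-shaped set is unbounded exactly when it contains a ray. So, by Proposition~\ref{prop:BNS}, the first assertion is equivalent to the finite generation theorem of \cite{BNS}. We do not use that theorem; the argument for the two formulas proves it along the way.

\subsection{A maximum principle}

\noindent
Suppose that a weight $f$ resembles, wherever it is large, a quasimorphism outside the amoeba. We show that geodesics for $\rho_f$ between points of $f^{-1}(0)$ avoid the region where $f$ is large.

\begin{prop}\label{prop:Max}
Let $f : G \to [0,\infty)$ be a Lipschitz function with the following property.
\begin{itemize}
	\item[$(\ast)$] Every sequence $(g_n)$ with $f(g_n) \to + \infty$ has a subsequence along which the functions $x \mapsto f(g_nx)-f(g_n)$ converge pointwise to a function at bounded distance from some $\beta \in Q(G) \backslash \A(G)$.
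\end{itemize}
Then there is $R \geq 0$ such that any two vertices $x,y \in f^{-1}(0)$ are connected inside $\{f \leq R\}$ by a path with at most $\rho_f(x,y)$ edges.
\end{prop}

\begin{proof}
The Cayley graph is locally finite and every edge has $f$-length at least $1$. So any two vertices $x,y$ are connected by a path of minimal $f$-length, and this path has at most $\rho_f(x,y)$ edges. It suffices to bound $f$ uniformly on the minimal paths with endpoints in $f^{-1}(0)$.

\medskip \noindent
Suppose that there is no such bound. We find minimal paths $\gamma_n$ with endpoints in $f^{-1}(0)$, and vertices $g_n$ at which $f$ is maximal on $\gamma_n$, such that $f(g_n) \to + \infty$. Parametrise $\gamma_n$ by an interval of integers so that $\gamma_n(0)=g_n$. Since $f$ is Lipschitz, the two ends of this interval tend to $-\infty$ and $+\infty$. Pass to a subsequence so that:
\begin{itemize}
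	\item the functions $f_n:= f(g_n \, \cdot)-f(g_n)$ converge pointwise to a function $\varphi$ at bounded distance from some $\beta \notin \A(G)$;
	\item the paths $g_n^{-1}\gamma_n$ converge pointwise to a bi-infinite path $\gamma : \Z \to G$.
\end{itemize}
By the choice of $g_n$, we have $\varphi(\gamma(k)) \leq 0 = \varphi(\gamma(0))$ for every $k \in \Z$. The $f_n$-length of a path $p$ is $e^{-f(g_n)}$ times the $f$-length of $g_np$, so the subpaths of $g_n^{-1}\gamma_n$ have minimal $f_n$-length. Comparing with any fixed path and letting $n \to +\infty$, we see that the finite subpaths of $\gamma$ have minimal $\varphi$-length.

\medskip \noindent
Let $\ell_k$ be the $\varphi$-length of the restriction of $\gamma$ to $[-k,k]$. As $\varphi-\beta$ is bounded, Proposition~\ref{prop:Criterion}(ii) provides a constant $C$ such that
\begin{equation}\label{eq:Max}
\ell_k = \rho_\varphi(\gamma(-k),\gamma(k)) \leq C \max \left( e^{\varphi(\gamma(-k))}, e^{\varphi(\gamma(k))} \right) \quad \text{for every } k \geq 1.
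\end{equation}
In particular, $\ell_k \leq C$. So the series $\sum_{k \in \Z} e^{\varphi(\gamma(k))}$ converges, and its terms tend to $0$. Applying \eqref{eq:Max} again, we obtain $\ell_k \to 0$. But $\ell_k \geq e^{\varphi(\gamma(0))}=1$, a contradiction.
\end{proof}

\subsection{Half-spaces}

\begin{proof}[Proof of Theorem~\ref{thm:HalfSpace}.]
First, let $\beta$ be focal. Rescaling $\beta$ only rescales $r$, so we can assume that $\beta \in \A(G)$ by Corollary~\ref{cor:Cofinal}. Let $\rho,D,L,t$ be as in Section~\ref{section:Criterion}. For every $k \geq 0$, condition (iii) of Proposition~\ref{prop:Criterion} fails for $u=t^{-k}$, so $\rho(t^{-k},st^{-k}) \geq e^{-D}$ for some $s \in S$. Set $x:=t^kst^{-k}$. Since $\beta(x)=\beta(s)$, it follows from \eqref{eq:Similarity} that
$$\rho(1,x) \geq e^{k\beta(t)-2D} \quad \text{and} \quad \rho(x^{-1},1) \geq e^{k\beta(t)-2D-L}.$$
One of $x$ and $x^{-1}$ lies in $\{\beta \leq 0\}$. Every edge of $\{\beta \leq r\}$ has $\beta$-length at most $e^r$, hence
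$$\Delta_\beta^r(2k\|t\|_S+1) \geq e^{k\beta(t)-2D-L-r}.$$
As $\Delta^r_\beta$ is non-decreasing, the first assertion holds with $c:=\beta(t)/(3\|t\|_S)$.

\medskip \noindent
Now assume that $\beta$ is not focal, and let $D,L,t$ be attached to $\beta$ as before. Fix $\epsilon>0$. By Corollary~\ref{cor:Cofinal}, $\epsilon\beta \notin \A(G)$. The function $f:= \max(0,\epsilon\beta)$ satisfies $(\ast)$. Indeed, if $f(g_n) \to +\infty$, then, for each fixed $x$, the difference $f(g_nx)-f(g_n)$ is eventually within $\epsilon D$ of $\epsilon\beta(x)$; and a diagonal argument gives a pointwise convergent subsequence. If $x,y \in \{\beta \leq 0\}$ and $d_S(x,y) \leq n$, then $\rho_f(x,y) \leq ne^{\epsilon Ln}$. By Proposition~\ref{prop:Max}, there is therefore $r(\epsilon) \geq 0$ such that
$$\Delta_\beta^{r(\epsilon)}(n) \leq ne^{\epsilon Ln} \quad \text{for every } n.$$
It remains to replace $r(\epsilon)$ with the fixed constant $r:=r(1)$. Choose $k$ with $k\beta(t) \geq r(\epsilon)+D$. Given a path in $\{\beta \leq r(\epsilon)\}$ with endpoints in $\{\beta \leq 0\}$, multiply its inner vertices on the right by $t^{-k}$. We get a sequence in $\{\beta \leq 0\}$ with the same endpoints, whose consecutive terms are at distance at most $2k\|t\|_S+1$. Hence
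$$\Delta_\beta^r(n) \leq \Delta_\beta^r(2k\|t\|_S+1) \cdot ne^{\epsilon Ln}.$$
The first factor is finite and independent of $n$. Since $\epsilon$ is arbitrary, the second assertion follows.
\end{proof}

\subsection{Normal subgroups}

\noindent
The lower bounds in Theorem~\ref{thm:Formula} come from the following lemma.

\begin{lemma}\label{lem:Commutator}
Let $\chi \in \A(G)$ be a character and let $g \in G$ satisfy $\chi(g)>0$. There are $x \in [G,G]$ and $c>0$ such that $\rho_\chi(1,g^nxg^{-n}) \geq ce^{n\chi(g)}$ for all large $n$.
\end{lemma}

\begin{proof}
Let $p:= \lim g^{-n}$ be the fixed point of $g$ in $\widehat{G}_\chi$. By Proposition~\ref{prop:Similarity}, there is $s \in S$ with $sp \neq p$. The only fixed point of $sgs^{-1}$ is $sp$, so $x:=sgs^{-1}g^{-1}$ does not fix $p$. We conclude from
$$e^{-n\chi(g)}\rho_\chi(1,g^nxg^{-n}) = \rho_\chi(g^{-n},xg^{-n}) \underset{n \to + \infty}{\longrightarrow} \rho_\chi(p,xp)>0. \qedhere$$
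\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Formula}.]
Write $A:= \A(G,N)$ and $\mu(g):= \sup_{\chi \in A} \chi(g) \geq 0$.

\medskip \noindent
Assume that $N$ has a finite generating set $T$. If $\chi \in A$, then $N$ acts isometrically on $(G,\rho_\chi)$, so $\rho_\chi(1,y) \leq M\|y\|_T$ for some $M$ and all $y \in N$. Lemma~\ref{lem:Commutator} thus gives $\gr_N(g) \geq \mu(g)$ for every $g \in G$. In particular, $\mu$ is finite on $S$, and $A$ is bounded. For $g \in S$, the element $g^nxg^{-n}$ has $S$-length at most $2n+\|x\|_S$, so the same lemma gives
$$\liminf_{n \to + \infty} \frac{\log^+ \Delta_N(n)}{n} \geq \frac{1}{2} \max_{s \in S} \mu(s).$$

\medskip \noindent
From now on, we only assume that $A$ is bounded, hence compact. We have to prove finite generation and the two upper bounds. Endow $V:=\Hom(G/N,\R)$ with an inner product, and define a morphism $\Phi : G \to V$ by $\langle \Phi(g),\chi \rangle=\chi(g)$. As $G/N$ is a finitely generated abelian group, the preimage under $\Phi$ of a bounded set is a finite union of cosets of $N$. Fix $\eta>0$ and a finite set $F \subset G$ containing $S$.

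\begin{claim}\label{claim:K}
There is a finite intersection $K \subset V$ of closed balls whose interior contains $A$, and such that $f(g):= \max_{\chi \in K} \chi(g)$ satisfies $f \leq \mu+\eta$ on $F$.
\end{claim}

\noindent
Let $g \in F$ with $\Phi(g) \neq 0$, and set $e:=\Phi(g)/|\Phi(g)|$, $m:= \mu(g)/|\Phi(g)|$, and $\eta':=\eta/|\Phi(g)|$. For $\chi \in A$ and $r>0$, we have $|\chi+re|^2 \leq r^2+2rm+|\chi|^2$. So, for $r$ large, $A$ lies in the interior of the ball with centre $-re$ and radius $r+m+\eta'$. The maximum of $\chi(g)$ over this ball is $\mu(g)+\eta$. We obtain $K$ by intersecting these balls with one large ball centred at the origin. Claim~\ref{claim:K} is proved.

\medskip \noindent
The function $f$ factors through $G/N$, vanishes on $N$, and is subadditive. Hence it is $\sigma$-Lipschitz, where $\sigma:= \max_S f$. Since $0$ is an interior point of $K$, there is $c>0$ such that $f \geq c|\Phi|$.

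\begin{claim}\label{claim:Star}
The function $f$ satisfies $(\ast)$.
\end{claim}

\noindent
Let $f(g_n) \to +\infty$, so that $|\Phi(g_n)| \to + \infty$. Along a subsequence, $\Phi(g_n)/|\Phi(g_n)|$ converges to a unit vector $e$. As $K$ is strictly convex, $\langle e, \cdot \rangle$ attains its maximum on $K$ at a single point $\chi$. This point belongs to the boundary of $K$, so $\chi \notin \A(G)$. Fix $x \in G$, and choose $\chi_n, \chi_n' \in K$ with $\chi_n(g_n)=f(g_n)$ and $\chi_n'(g_nx)=f(g_nx)$. Then
$$\chi_n(x) \leq f(g_nx)-f(g_n) \leq \chi_n'(x).$$
The directions of $\Phi(g_n)$ and of $\Phi(g_nx)$ both converge to $e$. So every accumulation point of $(\chi_n)$ or of $(\chi_n')$ maximises $\langle e, \cdot \rangle$ on $K$, and both sequences converge to $\chi$. Thus $f(g_nx)-f(g_n) \to \chi(x)$. Claim~\ref{claim:Star} is proved.

\medskip \noindent
Let $R$ be given by Proposition~\ref{prop:Max}. The set $\{f \leq R\}$ is a finite union of cosets of $N$. Let $U$ be a set of representatives for them, with $1 \in U$, and set $T:= N \cap USU^{-1}$. Given $y \in N$, there is a path $1=x_0, \ldots, x_k=y$ in $\{f \leq R\}$ with $k \leq \rho_f(1,y)$. Write $x_i=y_iu_i$ with $y_i \in N$ and $u_i \in U$. Then $y_0=1$, $y_k=y$, and $y_{i-1}^{-1}y_i \in T$ for every $i$. So the finite set $T$ generates $N$, and
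\begin{equation}\label{eq:Upper}
\|y\|_T \leq \rho_f(1,y) \quad \text{for every } y \in N.
\end{equation}
Let $g \in F$ and $x \in T$. Fixed words over $S$ for $g$ and $x$ define a path from $1$ to $g^nxg^{-n}$ with $O(n)$ edges. Each of its vertices is at bounded distance from a coset $g^kN$ with $0 \leq k \leq n$, so $f \leq nf(g)+O(1)$ along it. By \eqref{eq:Upper},
$$\gr_N(g) \leq f(g) \leq \mu(g)+\eta.$$
Next, let $y \in N$ with $\|y\|_S \leq n$. Each vertex of a $d_S$-geodesic from $1$ to $y$ is within $n/2$ of $N$, so $\rho_f(1,y) \leq ne^{\sigma n/2}$. By \eqref{eq:Upper},
$$\limsup_{n \to + \infty} \frac{\log^+ \Delta_N(n)}{n} \leq \frac{\sigma}{2} \leq \frac{1}{2} \max_{s \in S} \mu(s)+ \frac{\eta}{2}.$$
The left-hand sides of these two inequalities do not depend on $T$. As $F$ and $\eta$ are arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Main}.]
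By Theorem~\ref{thm:Formula}, assertion (iv) is equivalent to $\A(G,N) \neq \{0\}$; and, if $\A(G,N)=\{0\}$, then $N$ is finitely generated and subexponentially distorted. The implication $(i) \Rightarrow (ii)$ is trivial, and (ii) implies $\A(G,N) \neq \{0\}$ by Theorem~\ref{thm:Focal}(ii).

\medskip \noindent
Let $\chi \in \A(G,N)$ be non-zero. No element of $N$ is loxodromic in $\F_\chi$. By Lemma~\ref{lem:Commutator}, $N$ is unbounded for $\rho_\chi$, hence for $d_\chi$. This proves $(iv) \Rightarrow (iii)$.

\medskip \noindent
Finally, assume (iii). Then $N$ has a single limit point, and $G$ fixes it because $N$ is normal. The Busemann quasimorphism at this point vanishes on $N$. It is non-zero, since the action of $G$ is cobounded and unbounded. As $N$ is unbounded, the structure is focal by Lemma~\ref{lem:Lineal}. This proves (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Amenable}.]
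Every non-elementary action of an amenable group is focal, and its Busemann quasimorphism is a character. Apply Theorem~\ref{thm:Main} to $N=[G,G]$.
\end{proof}

\subsection{Two applications}

\noindent
Our first application starts from a distorted subgroup and uses the action that it produces.

\begin{cor}\label{cor:UEG}
Let $G=N \rtimes \langle t \rangle$, where $t$ has infinite order, $N$ is finitely generated, and $\gr_N(t)>0$. Let $k$ be an integer with $k \cdot \gr_N(t)> \log 3$. For every finite generating set of $G$ and every $n$, the ball of radius $(k+2)n$ has at least $2^n$ elements.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:Formula}, the character $\chi$ with $\chi(N)=0$ and $\chi(t)=\gr_N(t)$ lies in $\A(G)$. Consider a $\chi$-action without a global fixed point. Any generating set contains an element $s$ with $\chi(s) \leq - \gr_N(t)$, and an element $s'$ that moves $p:=p_s$. The elements $a:=s^k$ and $b:=s's^ks'^{-1}$ are similarities of ratio less than $1/3$, with distinct fixed points $p$ and $q:=s'p$. Let $B_p$ and $B_q$ be the open balls of radius $d(p,q)/2$ around $p$ and $q$. They are disjoint, $a$ maps $B_p \cup B_q$ into $B_p$, and $b$ maps it into $B_q$. So $a$ and $b$ generate a free semigroup, and both have length at most $k+2$.
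\end{proof}

\noindent
The second application goes in the opposite direction. Let $\mathcal{I}_g^b$ be the Torelli group of a compact oriented surface of genus $g$ with $b \in \{0,1\}$ boundary components. For $g \geq 4$, Church, Ershov, and Putman proved that every subgroup containing its commutator subgroup, such as the Johnson kernel, is finitely generated \cite{CEP}.

\begin{cor}\label{cor:Torelli}
For $g \geq 4$ and $b \in \{0,1\}$, every subgroup of $\mathcal{I}_g^b$ containing $[\mathcal{I}_g^b,\mathcal{I}_g^b]$ is subexponentially distorted in $\mathcal{I}_g^b$.
\end{cor}

\begin{proof}
Let $\chi$ be a non-zero character of $\mathcal{I}_g^b$. The proof of \cite[Theorem~A]{CEP} provides a finite generating set on which $\chi$ never vanishes and whose commutation graph is connected. (It is given for $b=1$, and it passes to the quotient $\mathcal{I}_g^0$.) In a $\chi$-action, each of these generators has a unique fixed point, and commuting generators have the same one. So there is a global fixed point, and $\chi \notin \A(\mathcal{I}_g^b)$ by Proposition~\ref{prop:Similarity}. We conclude by Theorem~\ref{thm:Formula}.
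\end{proof}

\section{Focal structures below general type structures}\label{section:Order}

\noindent
This section is devoted to Theorem~\ref{thm:Order}. Here $G$ is an arbitrary group, and we apply Theorem~\ref{thm:Focal} to a generating set that is already hyperbolic.

\begin{prop}\label{prop:GeneralType}
Let $[S]$ be a hyperbolic structure of general type and $\beta \in Q_S(G)$. Then $\epsilon\beta \in \A_S(G)$ for every sufficiently small $\epsilon>0$.
\end{prop}

\begin{proof}
We can assume that $\beta \neq 0$. Let $\delta$ be a hyperbolicity constant of $\Cayl(G,S)$, and let $L$ be a Lipschitz constant of $\beta$. If $e^{\epsilon L\delta} \leq \sqrt{2}$, then Lemma~\ref{lem:Frink} applies to $q(x,y):= e^{-\epsilon L (x|y)_1}$. For an edge $\{x,y\}$, we have $(x|y)_1 \geq \|x\|_S-1$ and $\beta(x) \geq -L\|x\|_S$, so $q(x,y) \leq e^{\epsilon L}e^{\epsilon\beta(x)}$. Therefore
$$e^{-\epsilon L(x|y)_1} \leq 2e^{\epsilon L} \rho_{\epsilon\beta}(x,y) \quad \text{for all distinct } x,y \in G.$$
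Fix $t$ with $\beta(t)>0$; it is loxodromic. Suppose that $\epsilon\beta \notin \A_S(G)$. By Proposition~\ref{prop:Criterion}(ii), $\rho_{\epsilon\beta}(t^{-n},gt^{-n}) \to 0$ for every $g \in G$, hence $(t^{-n}|gt^{-n})_1 \to + \infty$. So $G$ fixes the repelling point of $t$, which is impossible in an action of general type.
\end{proof}

\noindent
For instance, every non-zero homogeneous quasimorphism of a non-elementary hyperbolic group is focal. To apply the proposition in general, we need quasimorphisms that are bounded on $S$. The next lemma is a consequence of \cite{BF}; see \cite{OO} for closely related characterisations of the minimal structures of general type.

\begin{lemma}\label{lem:BF}
If a structure $[S]$ of general type strictly dominates an unbounded hyperbolic structure $[Y]$, then $Q_S(G)$ is infinite-dimensional.
\end{lemma}

\begin{proof}
We use the following form of \cite[Theorem~1]{BF}. Let $G$ act non-elementarily on a hyperbolic graph with base vertex $o$. Let $a,b$ be loxodromic elements with no common endpoint. Assume that there is no constant $B$ such that arbitrarily long segments of a quasi-axis of $a$ have $G$-translates in the $B$-neighbourhood of a quasi-axis of $b$. Then the homogenisations of the counting quasimorphisms $h_w$ of \cite{BF} span an infinite-dimensional space. By definition, $h_w(g)$ is a difference of two numbers in $[0,d(o,go)]$. So, for the graph $\Cayl(G,S)$, these homogenisations lie in $Q_S(G)$. It suffices to find $a$ and $b$.

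\medskip \noindent
Let $\tau_S$ and $\tau_Y$ denote the stable translation lengths. The following fact is standard.

\begin{fact}\label{fact:Extension}
There are a finite set $F \subset G$ and a constant $C$ such that every $g \in G$ satisfies $\tau_S(gf) \geq \|g\|_S-C$ for some $f \in F$.
\end{fact}

\noindent
Take three loxodromic elements with pairwise disjoint pairs of endpoints, and let $f_1,f_2,f_3$ be their $k$th powers. For $i \neq j$, the products $(f_i|f_j)_1$ and $(f_i^{-1}|f_j^{-1})_1$ are at most a constant $c$ independent of $k$. Given $g$, each of the inequalities $(g^{-1}|f_i)_1>c+\delta$ and $(g|f_i^{-1})_1>c+\delta$ holds for at most one $i$. So both fail for some $f=f_i$. All the Gromov products at the corners of the broken geodesic $1,g,gf,gfg,\ldots$ are then at most $c+\delta$. If $k$ is fixed large enough and $\|g\|_S$ is large, the local-to-global estimate \cite[Chapter~5, Theorem~16]{GH} gives $\tau_S(gf) \geq \|g\|_S-C$. The remaining $g$ are dealt with by increasing $C$. Fact~\ref{fact:Extension} is proved.

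\medskip \noindent
For $g$ loxodromic in $[S]$, set $\kappa(g):=\tau_Y(g)/\tau_S(g)$. Let $a$ be loxodromic in $[Y]$. It is loxodromic in $[S]$ too, and $\kappa(a)>0$. The set $Y$ is unbounded for $d_S$, so $\tau_S$ is unbounded on $YF$, whereas $\tau_Y$ is bounded there. Hence some $b \in YF$ is loxodromic in $[S]$ with $\kappa(b)<\kappa(a)$.

\medskip \noindent
Suppose that a constant $B$ as above exists. Then, for arbitrarily large $n$, we can write $a^n=u_nb^{m_n}v_n$ with $u_n,v_n$ bounded for $d_S$, hence also for $d_Y$. Necessarily $|m_n| \to + \infty$. Computing the limit of $\|a^n\|_Y/\|a^n\|_S$ in two ways, we find $\kappa(a)=\kappa(b)$, a contradiction. So $B$ does not exist. In particular, $a$ and $b$ have no common endpoint.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Order}.]
Let $[S]$ be of general type. By Proposition~\ref{prop:GeneralType} and Theorem~\ref{thm:Focal}, each non-zero $\beta \in Q_S(G)$ yields a focal structure $\F_{\epsilon\beta}$ lying between $\mathcal{L}_\beta$ and $[S]$. By Lemma~\ref{lem:Compare}, structures obtained from distinct rays of $Q_S(G)$ are not comparable. Applying this to $\beta$ and $-\beta$ proves (i). Together with Lemma~\ref{lem:BF}, it also proves (ii).

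\medskip \noindent
We turn to (iii). A focal structure with Busemann quasimorphism $\beta$ strictly dominates $\mathcal{L}_\beta$. Conversely, let $[S]$ be a hyperbolic structure that strictly dominates an unbounded structure $[Y]$. By (ii), it suffices to show that $[S]$ is not lineal. Suppose that it is, and let $t$ be loxodromic in $[Y]$, hence in $[S]$. By the Morse lemma, every $y \in Y$ is at uniformly bounded $d_S$-distance from some power $t^k$. Then $\|t^k\|_Y$ is uniformly bounded, and so are $|k|$ and $\|y\|_S$. Thus $[Y]=[S]$, a contradiction.
\end{proof}

\begin{cor}
Every acylindrically hyperbolic group has at least $2^{\aleph_0}$ pairwise non-comparable focal hyperbolic structures.
\end{cor}

\begin{proof}
By \cite[Theorem~2.6]{ABO}, such a group has two distinct comparable structures of general type. Apply Theorem~\ref{thm:Order}(ii).
\end{proof}

\section{Groups with prescribed focal characters}\label{section:Realisation}

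\noindent
We conclude by showing that Corollary~\ref{cor:Closed} gives the only restrictions on the set of characters in an amoeba. We identify $\R^n$ with $\Hom(\Z^n,\R)$.

\begin{thm}\label{thm:Realisation}
Let $n \geq 1$ and let $B \subset \R^n$ be closed and star-shaped. There is a finitely generated solvable group $G$ with $Q(G)=\Hom(G,\R)=\R^n$ and $\A(G)=B$.
\end{thm}

\noindent
We will remove the points outside $B$ by imposing linear relations in which one term outweighs all the others. In the theory of classical amoebas, this condition is known as lopsidedness \cite{Pur}. Given a finite family $\mathbf{q}=(q_1, \ldots, q_m)$ in $\Z^n$, with repetitions allowed, set
$$\sigma_{\mathbf{q}}(\chi):= 2 \sum_{k=1}^m e^{\chi(q_k)} \quad \text{for } \chi \in \R^n.$$

\begin{lemma}\label{lem:Lopsided}
There is a countable set $J$ of finite families such that $B= \{ \chi \in \R^n \mid \sigma_{\mathbf{q}}(\chi) \geq 1 \text{ for every } \mathbf{q} \in J\}$.
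\end{lemma}

\begin{proof}
There are only countably many finite families. So it suffices to find, for each $\psi \notin B$, a family $\mathbf{q}$ such that $\{\sigma_{\mathbf{q}}<1\}$ contains $\psi$ and is disjoint from $B$. As $\psi \neq 0$, we can assume that its first coordinate $\psi_1$ is positive, after permuting coordinates and changing a sign. Choose $0<a<\psi_1$ and rational numbers $r_i< \psi_i/\psi_1<r_i'$ for $2 \leq i \leq n$. Then $\psi$ belongs to
$$P:= \{ \chi \in \R^n \mid \chi_1>a \text{ and } r_i\chi_1<\chi_i<r_i'\chi_1 \text{ for } 2 \leq i \leq n\}.$$
If $a$ is close to $\psi_1$ and each $r_i$ is close to $r_i'$, then the points $(a/\chi_1)\chi$, $\chi \in P$, are all close to $\psi$, and so lie outside $B$. Since $B$ is star-shaped and $0<a/\chi_1<1$, it follows that $P \cap B= \emptyset$.

\medskip \noindent
Clearing denominators, we can define $P$ by finitely many inequalities $\chi(v_i)<-a_i$ with $v_i \in \Z^n$ and $a_i \geq 0$. For $k \geq 1$, let $\mathbf{q}$ consist of the vectors $kv_i$, each repeated $\lceil e^{ka_i} \rceil$ times. Then
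$$\sum_i e^{k(a_i+\chi(v_i))} \leq \sigma_{\mathbf{q}}(\chi) \leq 4 \sum_i e^{k(a_i+\chi(v_i))}.$$
The first inequality gives $\{\sigma_{\mathbf{q}}<1\} \subset P$. The second gives $\sigma_{\mathbf{q}}(\psi)<1$ for $k$ large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Realisation}.]
Let $J$ be given by Lemma~\ref{lem:Lopsided}. The wreath product $H:= \mathbb{D}_\infty \wr \mathbb{D}_\infty$ is solvable and generated by finitely many involutions. It contains a free abelian subgroup $W$ with a basis $(z_{\mathbf{q}})_{\mathbf{q} \in J}$. Let $\Lambda:= H \times \Z^n$, and write $x^q \in \Lambda$ for the element corresponding to $q \in \Z^n$. Let $M$ be the left $\Z[\Lambda]$-module with one generator $a$ and the relations
\begin{equation}\label{eq:Relations}
a= \left( z_{\mathbf{q}}+z_{\mathbf{q}}^{-1} \right) \left( x^{q_1}+ \cdots + x^{q_m} \right) a \quad \text{for } \mathbf{q}=(q_1, \ldots, q_m) \in J.
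\end{equation}
Define $G:= M \rtimes (\Lambda \times \{\pm 1\})$, where $-1$ acts on $M$ by negation. This group is solvable. It is generated by $a$ and $\Lambda \times \{\pm 1\}$, so it is finitely generated. Every character vanishes on $H \times \{\pm 1\}$, and also on $M$, whose elements are conjugate to their inverses. Hence $Q(G)=\Hom(G,\R)=\R^n$. Fix a character $\chi \neq 0$.

\medskip \noindent
Assume that $\chi \in B$. For each $\mathbf{q} \in J$, choose $\theta_{\mathbf{q}} \in \R$ with $\cos \theta_{\mathbf{q}} = 1/\sigma_{\mathbf{q}}(\chi)$. Let $\pi$ be the unitary representation of $H$ induced from the morphism $W \to \mathbb{S}^1$ given by $z_{\mathbf{q}} \mapsto e^{i\theta_{\mathbf{q}}}$. Its Hilbert space $\mathcal{V}$ contains a vector $v \neq 0$ with $\pi(z_{\mathbf{q}})v= e^{i \theta_{\mathbf{q}}}v$ for every $\mathbf{q}$. Extend $\pi$ to $\Lambda \times \{\pm 1\}$ by letting $x^q$ act as the scalar $e^{\chi(q)}$ and $-1$ as the scalar $-1$. Then $v$ satisfies the relations \eqref{eq:Relations}, so $a \mapsto v$ defines an equivariant morphism $M \to \mathcal{V}$. Letting $M$ act by the corresponding translations, we obtain a $\chi$-action of $G$ on $\mathcal{V}$ in which $a$ has no fixed point. By Proposition~\ref{prop:Similarity}, $\chi \in \A(G)$.

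\medskip \noindent
Assume that $\chi \notin B$, say $\sigma_{\mathbf{q}}(\chi)<1$ with $\mathbf{q} \in J$, and consider any $\chi$-action. Some element $x^q$ has a unique fixed point $p$. As $x^q$ is central in $\Lambda \times \{\pm 1\}$, this whole subgroup fixes $p$. For $u \in M$, let $\nu(u)$ be the distance from $p$ to its image under $u$. Since $M$ acts isometrically, $\nu$ is subadditive. Since the module action is conjugation in $G$, we also have $\nu(\lambda \cdot u)=e^{\chi(\lambda)}\nu(u)$ for every $\lambda \in \Lambda$. Now \eqref{eq:Relations} gives $\nu(a) \leq \sigma_{\mathbf{q}}(\chi) \nu(a)$, so $\nu(a)=0$. Thus $G$ fixes $p$. By Proposition~\ref{prop:Similarity}, $\chi \notin \A(G)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Amoeba}.]
The first assertion is Corollary~\ref{cor:Closed}. Items (i), (ii), and (iii) are given by Corollary~\ref{cor:Cofinal}, Proposition~\ref{prop:BNS}, and Theorem~\ref{thm:Formula} respectively. The converse is Theorem~\ref{thm:Realisation}.
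\end{proof}

\noindent
As a consequence, the BNS invariant constrains the focal characters only through the inclusion provided by Brown's theorem.

\begin{cor}\label{cor:Fsigma}
Let $C,E$ be subsets of the unit sphere $\mathbb{S}^{n-1} \subset \R^n$. The following assertions are equivalent:
\begin{itemize}
	\item there is a finitely generated group $G$ with $\Hom(G,\R)=\R^n$ such that $E$ is the set of focal unit characters and $-C$ is the complement of $\Sigma^1(G)$;
	\item $C$ is closed, $E$ is a countable union of closed sets, and $C \subset E$.
\end{itemize}
In this case, $G$ can be chosen solvable.
\end{cor}

\begin{proof}
Given $G$, Theorem~\ref{thm:Amoeba} shows that
$$C= \bigcap_{k \geq 1} \{\chi \in \mathbb{S}^{n-1} \mid k\chi \in \A(G)\} \quad \text{and} \quad E= \bigcup_{k \geq 1} \{\chi \in \mathbb{S}^{n-1} \mid \chi/k \in \A(G)\},$$
and that all the sets in braces are closed. Conversely, write $E= \bigcup_{k \geq 1} E_k$ with each $E_k$ closed. Apply Theorem~\ref{thm:Realisation} to the closed star-shaped set
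$$B:= \{0\} \cup \left( [0,\infty) \cdot C \right) \cup \bigcup_{k \geq 1} [0,1/k] \cdot E_k.$$
The directions of its non-zero points form $E$, and the directions of the rays it contains form $C$.
\end{proof}

\begin{remark}\label{rem:Baumslag}
The proof of Theorem~\ref{thm:Realisation} also computes the amoeba of Baumslag's finitely presented group $G=\Z[x^{\pm 1},(1+x)^{-1}] \rtimes \Z^2$, where the generators of $\Z^2$ act by multiplication by $x$ and $1+x$. Let $\chi=(u,v) \in \R^2$ be a non-zero character. If $1,e^u,e^v$ satisfy the three triangle inequalities, then some $z \in \mathbb{C}$ satisfies $|z|=e^u$ and $|1+z|=e^v$. Evaluation at $z$ gives a $\chi$-action on $\mathbb{C}$ without a global fixed point. Otherwise, in any $\chi$-action, $\Z^2$ fixes a point, and the associated function $\nu$ satisfies $\nu(x)=e^u\nu(1)$ and $\nu(1+x)=e^v\nu(1)$. As $\nu$ is even and subadditive, this forces $\nu(1)=0$, and $G$ fixes the point. Therefore
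$$\A(G)= \{ (\log |z|, \log |1+z|) \mid z \in \mathbb{C} \backslash \{0,-1\} \},$$
the classical amoeba of a line. It is a neighbourhood of the origin and contains exactly three rays issuing from it. So every non-zero character of $G$ is focal, although the complement of $\Sigma^1(G)$ has only three points.
\end{remark}

\end{document}
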